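\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\obj}{\mathrm{OBJ}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\optq}{\mathrm{OPT2}}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\spn}{\mathrm{span}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Ot}{\tilde{O}}

\begin{document}

\title{Tight Iteration Guarantees for Regression Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how many weighted least squares problems must be solved in order to minimize a sum of $k$ Euclidean norms to within a factor of $1+\epsilon$. Chin, M\k{a}dry, Miller and Peng showed that $\Ot(k^{1/3}\epsilon^{-8/3})$ suffice. For $\ell_1$ and $\ell_\infty$ regression, later work lowered the leading term to $k^{1/3}\epsilon^{-2/3}$.

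We show that $\Ot((k/\epsilon)^{1/3})$ solves suffice, with no assumption on conditioning. For $\epsilon\ge k^{-1/2}$ this is achieved by a short reweighting algorithm that does linear work between solves.

We also prove a matching lower bound. For deterministic algorithms that access a matrix with $n$ columns through products and exact weighted solves, the number of queries needed is $\min\{n,k,(k/\epsilon)^{1/3}\}$ up to logarithmic factors. For $\ell_1$ regression with $n\le k/2$ it is $\min\{n,\sqrt{k},(k/\epsilon)^{1/3}\}$, so the $\sqrt{k}$ iteration count of interior point methods is optimal in this model.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Many estimation tasks ask for a vector that makes a collection of residuals small, measured by the sum of their Euclidean lengths. Objectives of this kind appear in $\ell_1$ regression, total variation denoising \cite{ROF92} and the group LASSO \cite{YL06}. Given matrices $A_1,\dots,A_k$ and vectors $b_1,\dots,b_k$, the problem is
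\[
\min_{x\in\R^n}\ \sum_{i=1}^k \|A_ix-b_i\|_2 .
\]

If the norms are squared, this becomes a linear system, and in many applications that system can be solved in nearly-linear time. Chin, M\k{a}dry, Miller and Peng \cite{CMMP13} named the unsquared problem \emph{grouped least squares}. Their main theorem finds a $(1+\epsilon)$-approximation of a polynomially bounded instance by solving $\Ot(k^{1/3}\epsilon^{-8/3})$ reweighted copies of the squared problem. Throughout, $\Ot$ and $\tilde\Theta$ hide powers of $\log(k/\epsilon)$.

For $\ell_1$ and $\ell_\infty$ regression, the leading term has since come down to $k^{1/3}\epsilon^{-2/3}$, both by reweighting \cite{EV19} and by acceleration \cite{CJJ20}. The factor $\epsilon^{-2/3}$ is still present in the most recent work on grouped objectives \cite{MP26}. Interior point methods depend only logarithmically on $\epsilon$, but take $\sqrt{k}$ iterations. It is natural to ask whether $k^{1/3}$ can be combined with a logarithmic dependence on $\epsilon$, and if not, what the right trade-off is. We answer this for deterministic algorithms that use the solver as a black box.

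\begin{theorem}
\label{thm:main}
Let $0<\epsilon\le 1/4$. The number of products and solves (Definition~\ref{def:query}) that a deterministic algorithm needs in the worst case to find a $(1+\epsilon)$-approximate solution is
\begin{enumerate}
\item $\tilde\Theta\big(\min\{n,\ k,\ (k/\epsilon)^{1/3}\}\big)$ for grouped least squares with $k$ groups and $n$ variables;
\item $\tilde\Theta\big(\min\{n,\ \sqrt{k},\ (k/\epsilon)^{1/3}\}\big)$ for $\ell_1$ regression with $k$ rows and $n\le k/2$ variables.
\end{enumerate}
\end{theorem}

The upper bound uses the same linear systems as \cite{CMMP13}, with one scalar weight per group. It beats $\sqrt{k}$ whenever $\epsilon\gg k^{-1/2}$, where the earlier bounds required $\epsilon\gg k^{-1/4}$. The lower bound loses no logarithmic factors. It shows that the exponent of $k$ in \cite{CMMP13} was already optimal in this model, and that $k^{1/3}\,\mathrm{polylog}(k/\epsilon)$ solves are not enough.

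Section~\ref{sec:background} defines the problem and the model. Section~\ref{sec:applications} lists consequences of our first algorithm, and Section~\ref{sec:previous} reviews earlier work. Section~\ref{sec:algo} presents two algorithms and the lower bound, and derives Theorem~\ref{thm:main} from them. Their analyses are in Appendices~\ref{app:approx}, \ref{app:high} and \ref{app:lower}.

\section{Background and Formulations}
\label{sec:background}

We stack the $A_i$ into a matrix $A\in\R^{m\times n}$, which we may take to have full column rank, and the $b_i$ into $b\in\R^m$. For $f\in\R^m$ we write $f_i$ for the block of $f$ in group $i$. Norms without subscripts are Euclidean.

\begin{definition}
The \textbf{grouped least squares problem} is:

Input: $A\in\R^{m\times n}$, $b\in\R^m$, a partition of the rows into $k$ groups, and $\epsilon\in(0,1]$.

Output: a vector $x$ with $\obj(x)\le(1+\epsilon)\opt$, where
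\[
\obj(x)=\sum_{i=1}^k\|A_ix-b_i\|,\qquad \opt=\min_x\obj(x).
\]
\end{definition}

The terms in \cite{CMMP13} have the form $\|x-\bar x_i\|_{L_i}$ for positive semidefinite $L_i$. This is the case $L_i=A_i^TA_i$ and $b_i=A_i\bar x_i$. When every group is a single row, the problem is $\ell_1$ regression.

\subsection{Quadratic Minimization and Duality}

Given positive weights $w\in\R^k$, let $W$ be the $m\times m$ diagonal matrix with entry $w_i$ on each row of group $i$, and write $\|f\|_W^2=\sum_iw_i\|f_i\|^2$. The associated quadratic minimization problem is
\[
\optq(w)=\min_x\sum_i\frac{1}{w_i}\|A_ix-b_i\|^2 .
\]
Its minimizer $x(w)$ solves a linear system in $A^TW^{-1}A=\sum_iL_i/w_i$. We also define
\[
\K=\ker A^T,\qquad v(w)=W^{-1}(b-Ax(w)),\qquad U(w)=\tfrac12\optq(w)+\tfrac12\sum_iw_i,
\]
and the slacks $s_i(f)=\frac12(1-\|f_i\|^2)$ of a vector $f\in\R^m$. The following facts are standard.

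\begin{lemma}
\label{lem:quad}
Let $x=x(w)$ and $v=v(w)$.
\begin{enumerate}
\item $v\in\K$ and $\ip{b}{v}=\|v\|_W^2=\optq(w)$.
\item $\opt\le\obj(x)\le U(w)$, and $\ip{b}{f}\le\opt\cdot\max_i\|f_i\|$ for all $f\in\K$.
\item If $f\perp Ax$, and in particular if $f\in\K$, then
\begin{equation}
\label{eq:gap}
U(w)=\ip{b}{f}+\ip{w}{s(f)}+\tfrac12\|f-v\|_W^2 .
\end{equation}
Hence $U(w)=\max_{f\in\K}\big(\ip{b}{f}+\ip{w}{s(f)}\big)$, and $U$ is convex.
\end{enumerate}
\end{lemma}

\begin{proof}
The normal equations say $A^Tv=0$, so $\ip{b}{v}=\ip{b-Ax}{v}=\|v\|_W^2$. Part 2 follows from $t\le\frac12(t^2/w_i+w_i)$ and from $\ip{b}{f}=\ip{b-Ax^*}{f}$ for an optimal $x^*$. For Part 3, expand the square and use $\ip{f}{Wv}=\ip{f}{b}$.
\end{proof}

\subsection{Counting Linear System Solves}

\begin{definition}
\label{def:query}
A \textbf{black-box algorithm} is given $n$, $b$, $\epsilon$ and the partition. It learns about $A$ only through \textbf{queries}, each of which evaluates one of
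\[
x\mapsto Ax,\qquad y\mapsto A^Ty,\qquad (w,z)\mapsto(A^TW^{-1}A)^{-1}z
\]
at arguments of its choice. Computation between queries is unrestricted.
\end{definition}

One quadratic minimization, including the computation of $v(w)$, takes three queries. As in \cite{CMMP13}, we work in real arithmetic and treat solves as exact.

\section{Applications}
\label{sec:applications}

The consequences below use only our first algorithm, which takes $\Ot((k/\epsilon)^{1/3}+1/\epsilon)$ iterations (Theorem~\ref{thm:approx}).

\subsection{Total Variation Minimization}

In the isotropic and anisotropic total variation instances of \cite{CMMP13}, each $L_i$ is symmetric and diagonally dominant, and the total size is $O(m)$. Such systems have nearly-linear time solvers \cite{ST14}. Charging $\Ot(m)$ per solve, as is done in \cite{CMMP13}, the running time improves from $\Ot(m^{4/3}\epsilon^{-8/3})$ to $\Ot(m^{4/3}\epsilon^{-1/3}+m\epsilon^{-1})$.

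\subsection{Maxima of Norms}

Consider minimizing $\max_i\|g_i\|$ over an affine subspace $\mathcal F\subset\R^m$ that does not contain $0$. This includes $\ell_\infty$ regression. Choose $A$ and $b$ so that $\K=\spn\,\mathcal F$ and $\mathcal F=\{g\in\K:\ip{b}{g}=1\}$. By \eqref{eq:gap}, $v(w)$ maximizes $\ip{b}{f}-\frac12\|f\|_W^2$ over $\K$. So $v(w)=g/\|g\|_W^2$, where $g$ minimizes $\|g\|_W$ over $\mathcal F$.

Every quantity that drives our algorithm can be computed from the vectors $v(w)$. If $f$ is the dual vector it returns, then $f/\ip{b}{f}$ is a point of $\mathcal F$ of value at most $(1+\epsilon)/\opt$. By Lemma~\ref{lem:quad}, no point of $\mathcal F$ has value below $1/\opt$. So the same number of weighted least squares solves gives a $(1+\epsilon)$-approximation for this problem.

\subsection{Problems with Few Variables}
\label{sec:few}

Manoj and Ovsiankin \cite[Theorem 2]{MO25} use polylogarithmically many solves to sample and reweight $\Ot(n/\epsilon^2)$ groups so that, with constant probability, $\obj(x)$ is preserved to within $1\pm\epsilon$ for all $x$. They deduce a randomized algorithm with $\Ot(\sqrt n/\epsilon)$ solves, where $\Ot$ now also hides powers of $\log m$. Running our algorithm on their sample gives $\Ot(n^{1/3}/\epsilon)$.

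\section{Previous Algorithmic Results}
\label{sec:previous}

\subsection{Reweighted Least Squares}

The exponent $1/3$ originates in the maximum flow algorithm of Christiano et al.\ \cite{CKM11}, which \cite{CMMP13} extended to groups. Its key observation is that reweighting one badly congested edge changes the energy substantially. Our doubling step is this idea. Ene and Vladu \cite{EV19} obtained $\Ot(k^{1/3}\epsilon^{-2/3}+\epsilon^{-2})$ iterations for $\ell_1$ and $\ell_\infty$ regression. Theorem~\ref{thm:approx} halves both exponents of $1/\epsilon$ in this bound.

\subsection{Accelerated Methods}

Carmon et al.\ \cite{CJJ20} solve $\ell_\infty$ regression with $\Ot(k^{1/3}\epsilon^{-2/3})$ linear systems. Using Lewis weights, Jambulapati, Liu and Sidford \cite{JLS22} replace $k$ by the number of variables. Manoj and Patel \cite{MP26} extend that result to maxima of Euclidean norms, with block-diagonal weights. These two algorithms are randomized, and they can use fewer solves than ours when there are far fewer variables than groups.

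\subsection{Interior Point Methods}

Path following minimizes a sum of norms in $\Ot(\sqrt k)$ Newton steps \cite{NN94,XY97}. In general these steps put a matrix weight on each group, so they are not queries in our sense. For single rows the weights are scalars, and we use the following classical result.

\begin{fact}[\cite{Ren88,NN94}]
\label{fact:ipm}
For $\ell_1$ regression, path following with the barrier $-\sum_i\ln(1-f_i^2)$ on $\K$, started at $f=0$, gives $(1+\epsilon)$-approximate primal and dual solutions in $O(\sqrt k\log(2k/\epsilon))$ Newton steps. Each step takes $O(1)$ queries.
\end{fact}

Barriers were combined with reweighting by M\k{a}dry \cite{Mad13}. This line of work led to a maximum flow algorithm with running time $m^{4/3+o(1)}C^{1/3}$ for capacities at most $C$ \cite{KLS20}. That result relies on tools specific to graphs, but the form of its bound suggested ours.

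\subsection{Query Complexity}

Adversaries that choose the instance as queries arrive go back to Nemirovski and Yudin \cite{NY83}. For matrix games accessed through products alone, the complexity is $\epsilon^{-2/3}$ up to logarithmic factors \cite{KS24,KOS26}; see \cite{WF26} for randomized lower bounds. These lower bounds do not allow solves, and we know of no earlier lower bound for our problem that does.

Our second algorithm borrows two ideas from Karmarkar, O'Carroll and Sidford \cite{KOS26}: learning the troublesome part of a matrix explicitly, and controlling its size by a dyadic decomposition of time. Related cubic rates were recently obtained for smooth minimization over the $\ell_1$ ball \cite{Ouy26,LGD26}. The proof in \cite{LGD26}, like ours, bounds the movement of points chosen from nested sets.

\section{Solving Grouped Least Squares with the Fewest Solves}
\label{sec:algo}

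\subsection{Approximate Algorithm}
\label{sec:approx}

The first algorithm keeps a running average $f$ of the vectors $v(w)$, along with numbers $y_i\ge\|f_i\|$. The weight of group $i$ is $\mu\chi(y_i)$, where $\mu$ is lowered gradually. For a parameter $\delta$ slightly below $\epsilon$ we set
\[
\sigma(y)=\max\{1-y,\delta\},\qquad
\chi(y)=\exp\int_0^y\frac{dt}{\sigma(t)}=
\begin{cases}
1/(1-y) & 0\le y\le1-\delta,\\
\delta^{-1}e^{1+(y-1)/\delta} & y\ge 1-\delta .
\end{cases}
\]
Thus the weight follows a logarithmic barrier while the constraint $\|f_i\|\le1$ is slack, and follows multiplicative weights once it is nearly tight. Let $y^+$ be the number with $\chi(y^+)=2\chi(y)$. Pseudocode is given in Algorithm~\ref{alg:approx}.

\begin{algorithm}[ht]
\textsc{BarrierReweighting}

\underline{Input:} An instance $A,b$ with $k$ groups, and an error bound $\epsilon\in(0,1]$.

\underline{Output:} A solution $x$ and a dual certificate.
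\begin{algorithmic}[1]
\STATE $\delta\gets\epsilon/(8\ln(6k))$, \quad $\tau\gets\min\{\delta/32,\ (\delta/k)^{1/3}\}$
\STATE $\mu\gets\sqrt{\optq(\one)/k}$, \quad $y\gets0\in\R^k$, \quad $f\gets0\in\R^m$. If $\mu=0$, return $x(\one)$ and $0$.
\LOOP
\STATE $w_i\gets\mu\chi(y_i)$, \quad $x\gets x(w)$, \quad $v\gets v(w)$, \quad $u_i\gets\|v_i\|$
\STATE $\Gamma\gets\frac12\optq(w)+\frac12\sum_iw_iy_i^2-\ip{b}{f}$
\IF{$\Gamma\le k\mu$ and $k\mu\le\delta\,\obj(x)$}
\RETURN $x$ and $f/(1+\epsilon/8)$
\ELSIF{$\Gamma\le k\mu$}
\STATE \emph{Halving step:} $\mu\gets\mu/2$, and $y_i\gets y_i^+$ for all $i$
\ELSIF{$u_i>\sigma(y_i)/(4\tau)$ for some $i$}
\STATE \emph{Doubling step:} $y_i\gets y_i^+$ for one such $i$
\ELSE
\STATE \emph{Averaging step:} $y\gets(1-\tau)y+\tau u$, \quad $f\gets(1-\tau)f+\tau v$
\ENDIF
\ENDLOOP
\end{algorithmic}
\caption{Reweighting algorithm for grouped least squares}
\label{alg:approx}
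\end{algorithm}

The analysis uses the single potential $\Gamma$, a duality gap that stays at $O(k\mu)$. An averaging step lowers it by a $\tau$ fraction. Such a step is blocked only if some group with slack $\sigma$ has $u_i$ of order $\sigma/\tau$ or more. That group has weight at least $\mu/\sigma$, so its energy $w_iu_i^2$ is $\Omega(\mu\delta/\tau^2)$. Doubling its weight lowers $\Gamma$ by this amount, which is $\Omega(\tau k\mu)$ when $\tau^3\le\delta/k$. The details are in Appendix~\ref{app:approx}.

\begin{theorem}
\label{thm:approx}
On every instance, \textsc{BarrierReweighting} returns $x$ and $f\in\K$ with $\max_i\|f_i\|\le1$ and
\[
\obj(x)\le(1+\epsilon)\ip{b}{f}\le(1+\epsilon)\opt .
\]
With $\delta=\epsilon/(8\ln(6k))$, the number of iterations is
\[
O\Big(\big((k/\delta)^{1/3}+1/\delta\big)\log(k/\delta)\Big)=\Ot\big((k/\epsilon)^{1/3}+1/\epsilon\big).
\]
Each iteration takes one quadratic minimization and $O(m)$ further operations.
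\end{theorem}

\subsection{High-Accuracy Algorithm}
\label{sec:high}

The term $1/\epsilon$ dominates only when $\epsilon<k^{-1/2}$. To remove it, we use all past answers at once. They determine a subspace contained in $\K$ and a subspace containing $\K$. We minimize a smoothed dual objective over both, and query the results. Either the two minima are close, or the next pair of minimizers has moved far, which brings the minima closer. Groups on which the objective is very curved cost $O(1)$ extra queries each, and we show that there are few of them. The algorithm and its analysis are in Appendix~\ref{app:high}.

\begin{theorem}
\label{thm:high}
A deterministic black-box algorithm solves the grouped least squares problem with $\Ot\big(\min\{k,\ \sqrt k+(k/\epsilon)^{1/3}\}\big)$ queries.
\end{theorem}

This theorem bounds queries only. Between queries the algorithm minimizes explicit convex functions over known subspaces, and we do not claim that this takes nearly-linear time.

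\subsection{Lower Bound}
\label{sec:lower}

Our adversary maintains two vectors. The first could still lie in the range of $A$, which would make $\opt$ small. The second could still lie in $\K$, and it certifies that every solution seen so far is poor. We show that any query can be answered exactly while both remain possible, provided that they first move far enough in unexplored directions. We then show how to make many such moves without spoiling either vector. The proof is in Appendix~\ref{app:lower}.

\begin{theorem}
\label{thm:lower}
There is a constant $c>0$ such that the following holds for $0<\epsilon\le1/4$. Suppose a deterministic black-box algorithm makes fewer than $T$ queries, where $T$ is a positive integer.
\begin{enumerate}
\item If $T\le c\min\{n,k,(k/\epsilon)^{1/3}\}$, then it fails on some instance with $n$ variables and $k$ groups of $\max\{2,\lceil2n/k\rceil\}$ rows each.
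\item If $n\le k/2$ and $T\le c\min\{n,\sqrt k,(k/\epsilon)^{1/3}\}$, then it fails on some instance with $n$ variables and $k$ groups of one row each.
\end{enumerate}
In both cases $A^TA=I$, and the entries of $b$ are $0$ or $1$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
At least one query is always needed, so Theorem~\ref{thm:lower} gives the lower bounds. For the upper bounds, $n$ products reveal $A$, Theorem~\ref{thm:high} gives $\Ot(k)$, and Fact~\ref{fact:ipm} gives $\Ot(\sqrt k)$ for single rows. Finally,
\[
\min\{1/\epsilon,\sqrt k\}\le(1/\epsilon)^{1/3}(\sqrt k)^{2/3}=(k/\epsilon)^{1/3},
\]
so the better of Theorems~\ref{thm:approx} and~\ref{thm:high} uses $\Ot((k/\epsilon)^{1/3})$ queries.
\end{proof}

\section{Remarks}

The lower bound concerns black-box algorithms. It says nothing about methods that read the entries of $A$ or exploit graph structure, and it is not a bound on running time.

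Determinism cannot simply be dropped from Theorem~\ref{thm:main}. When $n\le\sqrt k$, deterministic algorithms need $\Omega(n)$ queries for high-accuracy $\ell_1$ regression, while the randomized method of Lee and Sidford \cite{LS19} uses $\Ot(\sqrt n)$ solves. We do not know whether randomization also helps when $n$ is comparable to $k$, or whether the bound in Section~\ref{sec:few} can be lowered to $\Ot((n/\epsilon)^{1/3})$.

It also remains open to match Theorem~\ref{thm:high} with nearly-linear work per query. We have not analyzed either algorithm in finite precision.

\appendix

\section{Analysis of the Approximate Algorithm}
\label{app:approx}

We use three properties of $\chi$, valid for all $y\ge0$:
\begin{equation}
\label{eq:chi}
1\le\chi(y)\sigma(y)\le1+\delta\chi(y),\qquad \chi(y)(1-y)\le1,\qquad y\le y^+\le y+\sigma(y).
\end{equation}
The first two follow from the formula for $\chi$ and the inequality $te^{1-t}\le1$. The third holds because $\sigma$ is nonincreasing and $\int_y^{y^+}dt/\sigma(t)=\ln2$.

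If $\mu=0$ at the start, then $\obj(x(\one))=0$ and there is nothing to prove. Otherwise, comparing the $\ell_1$ and $\ell_2$ norms on $\R^k$ shows that initially
\begin{equation}
\label{eq:init}
\opt\le k\mu\le\sqrt k\,\opt,\qquad \Gamma=k\mu/2 .
\end{equation}
A halving step occurs only if $k\mu>\delta\,\obj(x)\ge\delta\,\opt$. Together with the triangle inequality, this shows that in every iteration
\begin{equation}
\label{eq:inv}
\delta\,\opt\le2k\mu,\qquad f\in\K,\qquad\|f_i\|\le y_i\ \text{ for all } i .
\end{equation}
The next lemma collects the bounds on the potential. Primes denote values in the next iteration.

\begin{lemma}
\label{lem:potential}
Suppose that $\Gamma\le22k\mu$ in some iteration.
\begin{enumerate}
\item For all $i$ we have $y_i\le1+\epsilon/8$, and hence $y_i+\sigma(y_i)\le2$.
\item An averaging step gives $\Gamma'\le(1-\tau)\Gamma$.
\item A doubling step gives $\Gamma'\le\Gamma-\tau k\mu/128$.
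\item If $\Gamma\le k\mu$, then $U(w)\le2k\mu+\ip{b}{f}$, and a halving step gives $\Gamma'\le22k\mu'$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Part 1]
Let $Y=\max_iy_i$, and assume $Y\ge1$. By the definition of $\Gamma$ and Lemma~\ref{lem:quad},
\[
\tfrac12\mu\chi(Y)Y^2\le\Gamma+\ip{b}{f}\le\Gamma+Y\opt .
\]
So $\chi(Y)\le2(\Gamma+\opt)/\mu\le44k+4k/\delta\le15k/\delta$, using \eqref{eq:inv} and $\delta\le1/4$. The formula for $\chi$ gives $Y-1\le\delta\ln(15k/e)\le\delta\ln(6k)=\epsilon/8$.
\end{proof}

The current $x$ is a candidate for the next quadratic minimization, and its residual in group $i$ has length $w_iu_i$. Therefore
\[
\Gamma'\le\Phi(w',y',f'):=\frac12\sum_i\Big(\frac{w_i^2u_i^2}{w_i'}+w_i'(y_i')^2\Big)-\ip{b}{f'},
\qquad\text{while}\qquad \Gamma=\Phi(w,y,f).
\]

\begin{proof}[Proof of Part 2]
The function $\Phi(w,\cdot,\cdot)$ is convex, and $\Phi(w,u,v)=0$ by Lemma~\ref{lem:quad}. Hence $\Phi(w,y',f')\le(1-\tau)\Gamma$. It remains to show that replacing $w$ by $w'$ does not increase any term. Fix a group, drop its index, and let $\kappa=w'/w$. We need $u^2/\kappa+\kappa(y')^2\le u^2+(y')^2$, which is equivalent to
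\begin{equation}
\label{eq:overshoot}
(\kappa-1)\big(\kappa(y')^2-u^2\big)\le0 .
\end{equation}

Suppose $u\ge y$. Since no doubling step was taken, $y'-y=\tau(u-y)\le\sigma(y)/4$. So $\sigma\ge\frac34\sigma(y)$ on $[y,y']$, and
\[
0\le\ln\kappa\le\frac{4\tau(u-y)}{3\sigma(y)}\le\frac13,
\qquad\text{which gives}\qquad
\kappa-1\le e^{1/3}\ln\kappa\le\frac{2\tau(u-y)}{\delta}.
\]
If instead $u<y$, then $0\le1-\kappa\le-\ln\kappa\le\tau(y-u)/\delta$. In both cases $y'\le2$ and $\tau\le\delta/32$ give
\[
|\kappa y'-y'|\le|u-y|/8\le(1-\tau)|u-y|=|u-y'| .
\]
So either $\kappa\ge1$ and $y'\le\kappa y'\le u$, or $\kappa\le1$ and $y'\ge\kappa y'\ge u$. Both imply \eqref{eq:overshoot}.
\end{proof}

\begin{proof}[Proof of Part 3]
Only group $i$ changes, and $w_i'=2w_i$. We have $u_i>\delta/(4\tau)\ge8$ and $y_i^+\le2$, so
\[
\Gamma'-\Gamma\le\frac{w_i}{2}\Big(-\frac{u_i^2}{2}+8\Big)\le-\frac{w_iu_i^2}{8}
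\le-\frac{w_i\sigma(y_i)^2}{128\tau^2}\le-\frac{\mu\delta}{128\tau^2}\le-\frac{\tau k\mu}{128}.
\]
The last two steps use $w_i\sigma(y_i)\ge\mu$, $\sigma(y_i)\ge\delta$ and $\tau^3\le\delta/k$.
\end{proof}

\begin{proof}[Proof of Part 4]
By \eqref{eq:chi}, $\frac12w_i(1-y_i^2)\le w_i(1-y_i)\le\mu$. Therefore
\[
U(w)=\Gamma+\ip{b}{f}+\tfrac12\sum_iw_i(1-y_i^2)\le2k\mu+\ip{b}{f}\le 2k\mu+\tfrac98\opt .
\]
At a halving step $\delta\,\opt<k\mu$, so $\delta\sum_iw_i\le2\delta U(w)\le4k\mu$. The step leaves $w$ and $f$ unchanged. By \eqref{eq:chi} and Part 1,
\[
\Gamma'-\Gamma=\tfrac12\sum_iw_i\big((y_i^+)^2-y_i^2\big)\le2\sum_iw_i\sigma(y_i)\le2\Big(k\mu+\delta\sum_iw_i\Big)\le10k\mu .
\]
Hence $\Gamma'\le11k\mu=22k\mu'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
By \eqref{eq:init}, Lemma~\ref{lem:potential} and induction, $\Gamma\le22k\mu$ in every iteration. Averaging and doubling steps occur only when $\Gamma>k\mu$, and each lowers $\Gamma$ by at least $\tau k\mu/128$. So there are $O(1/\tau)$ iterations for each value of $\mu$. Halving requires $k\mu>\delta\,\opt$, so by \eqref{eq:init} there are $O(\log(k/\delta))$ values of $\mu$.

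On termination, Part 4 gives $\obj(x)\le U(w)\le2\delta\,\obj(x)+\ip{b}{f}$. By Part 1, the returned vector $\hat f=f/(1+\epsilon/8)$ has $\max_i\|\hat f_i\|\le1$. Since $\delta\le\epsilon/8$,
\[
\obj(x)\le\frac{1+\epsilon/8}{1-2\delta}\ip{b}{\hat f}\le(1+\epsilon)\ip{b}{\hat f}\le(1+\epsilon)\opt .\qedhere
\]
\end{proof}

\section{The High-Accuracy Algorithm and Its Analysis}
\label{app:high}

In this appendix the parameters are
\[
\Lambda=\ln(128k),\qquad\tau=\frac1{2\Lambda},\qquad\delta=\frac{\epsilon\tau}{60}.
\]
Let $\gap(w,f)=U(w)-\ip{b}{f}$. We call a triple $(\mu,w,f)$ with $\mu>0$ \emph{centered} if
\[
f\in\K,\qquad w_is_i(f)\ge\mu\ \text{ for all } i,\qquad\gap(w,f)\le30k\mu .
\]
In particular $\|f_i\|\le1$ for all $i$, so $\ip{b}{f}\le\opt$. The main step is the following.

\begin{lemma}
\label{lem:step}
Let $(\mu,w,f)$ be centered, with $\gap(w,f)>\max\{15k\mu,\ \epsilon U(w)/2\}$. Using $\Ot(\min\{k,\sqrt k+(k/\epsilon)^{1/3}\})$ queries, one can find a centered triple with the same $\mu$ whose gap is smaller by at least $2\tau k\mu$.
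\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:high}]
Let $\omega=\sqrt{\optq(\one)/k}$. If $\omega=0$, return $x(\one)$. Otherwise start from $(\omega/2,\omega\one,0)$. This triple is centered, with gap $2k\mu\le\sqrt k\,\opt$. Repeat the following.
\begin{enumerate}
\item If $\gap(w,f)\le\epsilon U(w)/2$, return $x(w)$.
\item Otherwise, if $\gap(w,f)\le15k\mu$, halve $\mu$.
\item Otherwise, apply Lemma~\ref{lem:step}.
\end{enumerate}
The triple stays centered, and the lemma is applied $O(1/\tau)$ times for each $\mu$. We stop at the latest when $30k\mu\le\epsilon\,\opt/2$, so there are $O(\log(2k/\epsilon))$ values of $\mu$. At the end, $\obj(x(w))\le U(w)\le\opt/(1-\epsilon/2)\le(1+\epsilon)\opt$.
\end{proof}

For the rest of this appendix we fix a triple as in Lemma~\ref{lem:step}, and put $\sigma_i=\mu/w_i+\delta$. From $\epsilon U(w)/2<30k\mu$ and $\sum_iw_i\le2U(w)$ we get
\begin{equation}
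\label{eq:sigma}
\delta U(w)\le\tau k\mu,\qquad w_i\sigma_i\ge\mu,\qquad\sum_iw_i\sigma_i\le2k\mu .
\end{equation}

\subsection{A Smoothed Dual Objective}

We use an exponential penalty, as in the exponential multiplier method \cite{TB93}. For $g\in\R^m$ let
\[
d_i(g)=\frac{s_i(g)-\mu/w_i}{\sigma_i},\qquad z_i(g)=w_ie^{-d_i(g)},\qquad c_i(g)=z_i(g)+\frac{w_i}4,
\]
\[
F(g)=\sum_i\sigma_iz_i(g)-\tfrac14\ip{w}{s(g)}-\ip{b}{g}.
\]
Then $\nabla F(g)_i=c_i(g)g_i-b_i$. Evaluating $F$ requires no queries.

\begin{lemma}
\label{lem:F}
\begin{enumerate}
\item For all $g$ and $g'$,
\[
F(g)-F(g')-\ip{\nabla F(g')}{g-g'}\ge\sum_i\sigma_i\Big(\sqrt{z_i(g)}-\sqrt{z_i(g')}\Big)^2+\frac12\sum_ic_i(g')\|g_i-g_i'\|^2 .
\]
In particular, $F$ is strongly convex.
\item If $g\perp Ax(w)$, then $F(f)-F(g)+\frac14\sum_i\sigma_iz_i(g)\le32k\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $z_i=z_i(g)$ and $z_i'=z_i(g')$. We have
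\[
\sigma_i\ln(z_i'/z_i)=s_i(g)-s_i(g')=-\ip{g_i'}{g_i-g_i'}-\tfrac12\|g_i-g_i'\|^2 .
\]
So the left side in Part 1 equals
\[
\sum_i\sigma_i\big(z_i-z_i'+z_i'\ln(z_i'/z_i)\big)+\frac12\sum_ic_i(g')\|g_i-g_i'\|^2 .
\]
Now use $\ln(z_i'/z_i)\ge2-2\sqrt{z_i/z_i'}$.

For Part 2, \eqref{eq:gap} gives $-\ip{b}{g}\ge\ip{w}{s(g)}-U(w)$. Since $s_i(g)\ge\sigma_id_i(g)$ and $e^{-d}+d\ge0$,
\[
F(g)\ge\sum_iw_i\sigma_i\Big(e^{-d_i(g)}+\tfrac34d_i(g)\Big)-U(w)\ge\frac14\sum_i\sigma_iz_i(g)-U(w).
\]
Centering gives $d_i(f)\ge0$ and $s_i(f)\ge0$, so $F(f)\le2k\mu-\ip{b}{f}$ by \eqref{eq:sigma}. Subtracting the two bounds proves the claim.
\end{proof}

Call $g$ an \emph{inner point} if it minimizes $F$ on a subspace $G$ with $f\in G\subseteq\K$. Then $F(g)\le F(f)$ and $\nabla F(g)\perp f-g$. So Lemma~\ref{lem:F} and \eqref{eq:sigma} give
\begin{equation}
\label{eq:inner}
\sum_i\sigma_iz_i(g)\le128k\mu,\qquad z_i(g)\le128k\,w_i,\qquad z_i(g)\|g_i-f_i\|^2\le64k\mu .
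\end{equation}

Let $e_i\in\R^m$ equal $f_i$ on group $i$ and $0$ elsewhere. The next lemma says that $F$ is smooth between inner points, except along the directions $e_i$ for which $z_i$ is large.

\begin{lemma}
\label{lem:smooth}
Let $g$ and $g'$ be the inner points of subspaces $G\subseteq G'$, and write $z_i=z_i(g)$ and $z_i'=z_i(g')$. Let $\theta\ge k$ and $H=\{i:\max\{z_i,z_i'\}>\theta\mu\}$. Then
\[
\Big\|\nabla F(g')-\nabla F(g)-\sum_{i\in H}(z_i'-z_i)e_i\Big\|_{W^{-1}}^2\le O(\theta)\,\big(F(g)-F(g')\big).
\]
\end{lemma}

\begin{proof}
Let $\Delta=F(g)-F(g')$ and $D_i=\sigma_i(\sqrt{z_i}-\sqrt{z_i'})^2$. Since $\nabla F(g')\perp g-g'$, Lemma~\ref{lem:F} gives $\sum_iD_i\le\Delta$ and $\sum_ic_i(g')\|g_i-g_i'\|^2\le2\Delta$.

Let $\bar z_i=\max\{z_i,z_i'\}$. Let $\bar g_i=g_i'$ if $z_i'\ge z_i$, and $\bar g_i=g_i$ otherwise. Block $i$ of $\nabla F(g')-\nabla F(g)$ equals
\[
\min\{c_i(g),c_i(g')\}\,(g_i'-g_i)+(z_i'-z_i)(\bar g_i-f_i)+(z_i'-z_i)f_i .
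\]
We bound the squared $W^{-1}$-norm of each of the three parts. The first is at most $258k\Delta$, because $c_i(g')\le129k\,w_i$. For the other two we use
\[
\frac{(z_i'-z_i)^2}{w_i}\le\frac{4\bar z_iD_i}{w_i\sigma_i}\le\frac{4\bar z_i}{\mu}D_i .
\]
By the last inequality in \eqref{eq:inner}, the second part contributes at most $256k\Delta$. The third part remains only for $i\notin H$. There $\bar z_i\le\theta\mu$ and $\|f_i\|\le1$, so it contributes at most $4\theta\Delta$.
\end{proof}

\subsection{Minimizing over Inner and Outer Subspaces}

Every $y\in\R^m$ can be written uniquely as $y=Py+WQy$, with $Py$ in the range of $A$ and $Qy\in\K$. Here $P=A(A^TW^{-1}A)^{-1}A^TW^{-1}$, so three queries give both parts. After decomposing a spanning set of a subspace $Z$, we know subspaces on both sides of $\K$:
\[
QZ\subseteq\K\subseteq(PZ)^\perp .
\]

\begin{lemma}
\label{lem:pair}
If $a\perp QZ$ and $h\perp PZ$, then $\ip{a}{h}\le\|a-p\|_{W^{-1}}\|Wh-q\|_{W^{-1}}$ for all $p,q\in Z$.
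\end{lemma}

\begin{proof}
Use the inner product $[y,y']=\ip{y}{W^{-1}y'}$ and its norm. In it, $P$ and $\bar P=I-P=WQ$ are orthogonal projections. Let $\tilde h=Wh$. The hypotheses say that $a$ is orthogonal to $\bar PZ$ and $\tilde h$ is orthogonal to $PZ$. Therefore
\[
\ip{a}{h}=[a,\tilde h]=[P(a-p),P\tilde h]+[\bar Pa,\bar P(\tilde h-q)] .
\]
By Pythagoras, $P\tilde h$ is no longer than $P(\tilde h-q)$, and $\bar Pa$ is no longer than $\bar P(a-p)$. The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\begin{lemma}
\label{lem:solve}
Using $\Ot(\min\{k,\sqrt k+(k/\epsilon)^{1/3}\})$ queries, one can find an inner point $\hat f$ such that the weights $\hat w=c(\hat f)$ satisfy $\|\hat f-v(\hat w)\|_{\hat W}^2\le2k\mu$.
\end{lemma}

\begin{proof}
We choose a threshold $\theta\ge k$ and a number of rounds $N=2^\ell$ below. Start with $Z_0=\spn\{b,Wf\}$, so that $f\in QZ_0$ and $Ax(w)\in PZ_0$. For $t=0,\dots,N$ let
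\[
g_t=\arg\min_{QZ_t}F,\qquad h_t=\arg\min_{(PZ_t)^\perp}F,\qquad a_t=-\nabla F(g_t),\qquad\Gamma_t=F(g_t)-F(h_t).
\]
Call group $i$ \emph{heavy} at time $t$ if $z_i(g_t)>\theta\mu$. Form $Z_{t+1}$ from $Z_t$ by adding $a_t$, $Wh_t$, and the vectors $e_i$ of the groups that are heavy for the first time. If $M$ groups are heavy at some time $t\le N$, this takes $O(N+M)$ queries.

The values $F(g_t)$ are nonincreasing, the values $F(h_t)$ are nondecreasing, and $\min_\K F$ lies between them. By Lemma~\ref{lem:F}, $\Gamma_0\le32k\mu$.

\emph{Progress in a round.} Suppose that no group is heavy for the first time at $t+1$. Then $Z_{t+1}$ contains $a_t$, $Wh_t$, and $e_i$ for every $i$ that is heavy at $t$ or $t+1$. We have $a_{t+1}\perp QZ_{t+1}$, and in particular $a_{t+1}\perp g_{t+1}$. Convexity and Lemmas~\ref{lem:pair} and~\ref{lem:smooth} give
\[
\Gamma_{t+1}\le\ip{a_{t+1}}{h_{t+1}}\le O(\sqrt\theta)\sqrt{F(g_t)-F(g_{t+1})}\ \|h_{t+1}-h_t\|_W .
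\]
Since $\nabla F(h_t)\perp h_{t+1}-h_t$ and $c_i\ge w_i/4$, Lemma~\ref{lem:F} gives $\|h_{t+1}-h_t\|_W^2\le8(F(h_{t+1})-F(h_t))$. Hence $\Gamma_{t+1}\le O(\sqrt\theta)(\Gamma_t-\Gamma_{t+1})$. This applies in all but at most $M$ rounds, so for $N\ge M$,
\begin{equation}
\label{eq:rate}
\Gamma_N\le32k\mu\cdot\exp\big(-\Omega((N-M)/\sqrt\theta)\big).
\end{equation}

\emph{Counting heavy groups.} Let $\phi_{t,i}=\sqrt{\sigma_iz_i(g_t)}$. For $t<t'$, Lemma~\ref{lem:F} gives
\[
\sum_i(\phi_{t,i}-\phi_{t',i})^2\le F(g_t)-F(g_{t'}).
\]
We argue as in the Rademacher--Menshov inequality. Every initial segment of $[0,N]$ is a union of at most $\ell+1$ dyadic intervals, so
\[
\max_{t\le N}(\phi_{t,i}-\phi_{0,i})^2\le(\ell+1)\sum_{\text{dyadic }[t,t']}(\phi_{t,i}-\phi_{t',i})^2 .
\]
Sum this over $i$. For each of the $\ell+1$ interval lengths, the differences of $F$ telescope to at most $32k\mu$. With \eqref{eq:inner} at $t=0$, we get $\sum_i\sigma_i\max_tz_i(g_t)=O(k\mu\log^2N)$. A group that is ever heavy contributes at least $\delta\theta\mu$ to this sum. Therefore
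\[
M\le\min\Big\{k,\ O\Big(\frac{k\log^2N}{\delta\theta}\Big)\Big\}.
\]

\emph{Choice of parameters.} One choice is $\theta=k$ and $N=\Theta(k+\sqrt k\log(k/\delta))$. The other is $\theta=k+(k/\delta)^{2/3}$ and $N=\Theta(\sqrt\theta\log^2(k/\delta))$, for which $M=O(\sqrt\theta\log^2N)$. We take the cheaper one. With large enough constants we have $M\le N/2$, and \eqref{eq:rate} gives $\Gamma_N\le c_0\delta\mu$ for any desired constant $c_0>0$. Let $\hat f=g_N$.

\emph{Accuracy.} Let $g^*$ minimize $F$ on $\K$. Apply Lemma~\ref{lem:smooth} to $\hat f$ and $g^*$ with threshold $128k/\delta$, for which $H$ is empty by \eqref{eq:inner}. For small enough $c_0$, it gives
\[
\|\nabla F(\hat f)-\nabla F(g^*)\|_{W^{-1}}^2\le O(k/\delta)\,\Gamma_N\le k\mu/2 .
\]
Let $\rho=\hat f-v(\hat w)\in\K$. Then $\hat W\rho=\nabla F(\hat f)+Ax(\hat w)$. Both $Ax(\hat w)$ and $\nabla F(g^*)$ are orthogonal to $\K$, so $\|\rho\|_{\hat W}^2=\ip{\nabla F(\hat f)-\nabla F(g^*)}{\rho}$. By Cauchy--Schwarz and $\hat w\ge w/4$, we get $\|\rho\|_{\hat W}^2\le2k\mu$.
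\end{proof}

\subsection{Returning to a Centered Triple}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
Take $\hat f$ and $\hat w$ from Lemma~\ref{lem:solve}, and write $d_i=d_i(\hat f)$. By \eqref{eq:inner}, $d_i\ge-\Lambda$. Define
\[
w'=(1-\tau)w+\tau\hat w,\qquad f'=(1-\tau)f+\tau\hat f,\qquad w''=\frac{w'}{1-\delta},\qquad f''=(1-\delta)f' .
\]
We show that $(\mu,w'',f'')$ is the required triple.

\emph{Slacks.} For $d\ge-\Lambda$ we have $e^{-d}\ge1-d/(1+\tau d)$. For $d\ge0$ this follows from $e^{-d}\ge(2-d)/(2+d)$ and $\tau\le1/2$. For $d=-t<0$, we have $\tau t\le1/2$ and $\tau\le1/4$, so $t/(1-\tau t)\le t+2\tau t^2\le e^t-1$. Consequently
\[
w_i'\ge w_i\big(1+\tau(e^{-d_i}-1)\big)\ge\frac{w_i}{1+\tau d_i}.
\]
Since $s_i$ is concave, $s_i(f)\ge\mu/w_i$ and $s_i(\hat f)=\mu/w_i+\sigma_id_i$,
\[
s_i(f')\ge\frac{\mu}{w_i}(1+\tau d_i)+\tau\delta d_i\ge\frac{\mu}{w_i'}-\frac\delta2 .
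\]
Using concavity again with $s_i(0)=1/2$, we get $s_i(f'')\ge(1-\delta)s_i(f')+\delta/2\ge\mu/w_i''$.

\emph{Gap.} Let $\gamma=\gap(w,f)$ and $\hat\gamma=\gap(\hat w,\hat f)$. Since $\mu\le w_i\sigma_i$,
\[
z_i(\hat f)s_i(\hat f)=e^{-d_i}(\mu+w_i\sigma_id_i)\le w_i\sigma_i(1+d_i)e^{-d_i}\le w_i\sigma_i .
\]
So \eqref{eq:gap}, \eqref{eq:sigma} and Lemma~\ref{lem:solve} give $\hat\gamma\le3k\mu+\frac14\ip{w}{s(\hat f)}$. By \eqref{eq:gap} and $\ip{b}{f}\le\opt\le U(\hat w)$,
\[
\ip{w}{s(\hat f)}\le U(w)-\ip{b}{\hat f}\le\gamma+\hat\gamma .
\]
Hence $\hat\gamma\le4k\mu+\gamma/3\le\gamma-6k\mu$, because $\gamma>15k\mu$. By convexity of $U$, $\gap(w',f')\le\gamma-6\tau k\mu$. Finally, $U(w'')\le U(w')/(1-\delta)$ and $\ip{b}{f''}\le\opt$, so
\begin{align*}
\gap(w'',f'')&\le\frac{\gap(w',f')}{1-\delta}+\Big(\frac1{(1-\delta)^2}-1\Big)\ip{b}{f''}\\
&\le\gamma-6\tau k\mu+60\delta k\mu+3\delta\,\opt\le\gamma-2\tau k\mu .
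\end{align*}
The last step uses $60\delta\le\tau$ and \eqref{eq:sigma}.
\end{proof}

\section{Proof of the Lower Bound}
\label{app:lower}

The adversary keeps a subspace $V$ that it has promised lies in the range of $A$, and a subspace $G$ that it has promised lies in $\K$. It also keeps two vectors $a,f\in\R^m$. We call $(V,G,a,f)$ a \emph{position} if
\[
V\perp G,\qquad a\perp G,\qquad f\perp V .
\]
In a position, either $a$ can still be placed in the range of $A$, or $f$ can still be placed in $\K$, whichever the adversary prefers.

\subsection{Answering One Query}

\begin{lemma}
\label{lem:answer}
Let $(V,G,a,f)$ be a position with $\dim V+\dim G+2<m$. Given weights $w$ and $y\in\R^m$, let $\mathcal N=V+WG+\spn\{a,Wf,y\}$. Suppose that $\xi,\zeta\in\R^m$ satisfy
\[
W^{-1}\xi\perp\mathcal N,\qquad\zeta\perp\mathcal N,\qquad\zeta\perp\xi,\qquad\|\xi\|_{W^{-1}}\|\zeta\|_W\ge2|\ip{a}{f}| .
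\]
Then $\ip{a+\xi}{f+\zeta}=\ip{a}{f}$, and there are $v$ and $g$ with $y=v+Wg$ such that $(V+\R v,\ G+\R g,\ a+\xi,\ f+\zeta)$ is a position.
\end{lemma}

\begin{proof}
Multiply $V,a,y,\xi$ by $W^{-1/2}$, and multiply $G,f,\zeta$ by $W^{1/2}$. This reduces the lemma to the case $W=I$. Now $\xi$ and $\zeta$ are orthogonal to each other and to $V,G,a,f,y$, which gives the first claim.

Let $\mathcal V=V+\R(a+\xi)$ and $\mathcal G=G+\R(f+\zeta)$. Write $u\in\mathcal V$ and $h\in\mathcal G$ as $u=u_0+\alpha\xi$ and $h=h_0+\beta\zeta$, with $u_0\in V+\alpha a$ and $h_0\in G+\beta f$. Then $\ip{u_0}{h_0}=\alpha\beta\ip{a}{f}$, so
\[
\|u+h\|^2=\|u_0-h_0\|^2+4\alpha\beta\ip{a}{f}+\alpha^2\|\xi\|^2+\beta^2\|\zeta\|^2\ge\|u_0-h_0\|^2 .
\]
Hence $|\ip{y}{u-h}|=|\ip{y}{u_0-h_0}|\le\|y\|\,\|u+h\|$. So the map $u+h\mapsto\ip{y}{u-h}$ is a well-defined linear functional on $\mathcal V+\mathcal G$, of norm at most $\|y\|$. Represent it by a vector $z\in\mathcal V+\mathcal G$. Since $\mathcal V+\mathcal G\ne\R^m$, we can add to $z$ a vector orthogonal to this subspace so that $\|z\|=\|y\|$.

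Put $v=(y+z)/2$ and $g=(y-z)/2$. Then $v\perp g$, $g\perp\mathcal V$ and $v\perp\mathcal G$. Together with $V\perp G$, $a+\xi\perp G$ and $f+\zeta\perp V$, these are the conditions for a position.
\end{proof}

\subsection{Moving Far under Linear Constraints}

We need long vectors $\xi$ and $\zeta$ that satisfy many linear constraints and keep each coordinate of $a$ and $f$ in a prescribed range. We build them from vectors that are close to coordinate vectors.

\begin{lemma}
\label{lem:spike}
Let $r$ and $\ell$ be positive integers, let $I$ be a set of more than $8r\ell$ indices, and let $C\subseteq\R^I$ be a subspace of dimension at most $r$. There are $j\in I$ and $\eta\in\R^I$ with $\eta\perp C$ and
\[
\eta_j=1,\qquad\max_{i\ne j}|\eta_i|\le1/\ell,\qquad\sum_{i\ne j}\eta_i^2\le1/\ell .
\]
\end{lemma}

\begin{proof}
For $j\in E\subseteq I$, call $(E,j)$ \emph{good} if some $\eta\perp C$ supported on $E$ has $\eta_j=1$ and $\|\eta\|^2\le2$. Let $\Pi$ be the orthogonal projection of $\R^E$ onto its vectors that are orthogonal to $C$. Then $\sum_{j\in E}(1-\Pi_{jj})\le r$, so all but at most $2r$ indices $j\in E$ have $\Pi_{jj}\ge1/2$. For such $j$, column $j$ of $\Pi$ divided by $\Pi_{jj}$ has squared norm $1/\Pi_{jj}\le2$, so $(E,j)$ is good.

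Choose $j\in I$ and disjoint sets $E_1,\dots,E_{2\ell}\subseteq I\setminus\{j\}$ of size $4r$, uniformly at random. Given the set $E_t\cup\{j\}$, the index $j$ is uniform in it. So each pair $(E_t\cup\{j\},j)$ is good with probability at least $1/2$, and some outcome has $\ell$ good pairs. Away from $j$, the $\ell$ corresponding vectors have disjoint supports and norm at most $1$. Their average is the required $\eta$.
\end{proof}

The next lemma freezes coordinates that approach the boundary, as in partial coloring arguments \cite{LM15}.

\begin{lemma}
\label{lem:walk}
Let $B\ge1$ and $BT\le k/1000$. Start with $p=0\in\R^k$. In each of $T$ rounds we are given a set $S$ of at least $k/2$ indices and at most $7T$ vectors, both of which may depend on the past. In each round we can add to $p$ a vector that
\begin{enumerate}
\item is supported on $S$,
\item is orthogonal to $\one$ and to the given vectors, and
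\item has squared norm at least $kB/(56T)$,
\end{enumerate}
in such a way that $p\in[-1,B+1]^k$ throughout.
\end{lemma}

\begin{proof}
Each round consists of $J=\lceil k/(56BT)\rceil$ moves, so there are at most $k/(28B)$ moves in all. Every move marks one index. Let $I$ be the set of unmarked $i\in S$ with $|p_i|\le1/2$. We show below that $|I|\ge k/4$.

Let $C$ be spanned by the restrictions to $I$ of the given vectors, of $\one$, of $p$, and of the sum of the earlier moves in this round. Apply Lemma~\ref{lem:spike} with $r=10T$ and $\ell=\lceil2B\rceil$. This is allowed because $8r\ell\le240BT<k/4$. Scaling the result by $B$ gives $\eta\perp C$, supported on $I$, with
\[
\eta_j=B,\qquad\max_{i\ne j}|\eta_i|\le1/2,\qquad\sum_{i\ne j}\eta_i^2\le B/2 .
\]
The move adds $\eta$ to $p$ and marks $j$. This keeps $p$ in $[-1,B+1]^k$. Each move is orthogonal to the sum of the earlier moves in its round, so the total for the round has squared norm at least $JB^2\ge kB/(56T)$.

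It remains to bound $|I|$. Let $\Theta$ be the sum of $p_i^2$ over unmarked $i$. Since $\eta\perp p$, a move changes $\Theta$ by
\[
-p_j^2-2p_jB+\sum_{i\ne j}\eta_i^2\le3B/2 .
\]
So $\Theta\le3k/56$ at all times, and at most $12k/56$ unmarked indices have $|p_i|>1/2$. At most $2k/56$ indices are marked. Hence $|I|\ge k/2-14k/56=k/4$.
\end{proof}

\subsection{The Adversary}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
In both parts $m\ge2n$. By taking $c$ small we may assume $T\le n/3$ and $T\le k/1000$. We treat the output $x$ of the algorithm as one more query for $Ax$, so there are at most $T$ queries. Each query will add at most two dimensions to $V$ and one to $G$. Thus $\dim V\le2T<n$ and $\dim V+\dim G+2\le3T+2<m$ throughout.

\emph{The two vectors.} Let $b$ be $1$ on the first row of each group and $0$ elsewhere. We run two copies of Lemma~\ref{lem:walk}, with vectors $p,q$ and parameters $B_p,B_q$. Let $B_p=k/(1000T)$. Let $a$ equal $2\epsilon-p_i/2$ on the first row of group $i$, and $0$ elsewhere. For $f$ we take
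\begin{align*}
\text{Part 1:}\quad&f_i=\big(1-\epsilon,\ \tfrac12\sqrt\epsilon\,q_i,\ 0,\dots,0\big),&&B_q=1;\\
\text{Part 2:}\quad&f_i=1-\epsilon-\epsilon q_i,&&B_q=\min\{B_p,1/\epsilon\}.
\end{align*}
The entries of $p$ sum to zero, as do those of $q$. The ranges in Lemma~\ref{lem:walk} and $\epsilon\le1/4$ imply that $b-a$ is nonnegative, and that at all times
\begin{equation}
\label{eq:witness}
\sum_i\|b_i-a_i\|=(1-2\epsilon)k,\qquad\max_i\|f_i\|\le1,\qquad\ip{b}{f}=(1-\epsilon)k .
\end{equation}
Initially $V=G=\{0\}$ and $\ip{a}{f}=2\epsilon(1-\epsilon)k$. This inner product will never change.

\emph{Projections.} Given $(w,y)$, we produce $\xi$ and $\zeta$ for Lemma~\ref{lem:answer}. Let $\bar w$ be a median of the weights. Run one round for $p$ with $S=\{i:w_i\le\bar w\}$, and let $\xi$ be the resulting change in $a$. Then run one round for $q$ with $S=\{i:w_i\ge\bar w\}$, and let $\zeta$ be the resulting change in $f$. The orthogonality conditions of Lemma~\ref{lem:answer} are at most $3T+4\le7T$ homogeneous linear constraints on each increment, so we can impose them.

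By the choice of supports, $\|\xi\|_{W^{-1}}\|\zeta\|_W\ge\|\xi\|\|\zeta\|$. Lemma~\ref{lem:walk} gives $\|\xi\|^2=\Omega(k^2/T^2)$. It gives $\|\zeta\|^2=\Omega(\epsilon k/T)$ in Part 1, and $\|\zeta\|^2=\Omega(\epsilon^2kB_q/T)$ in Part 2. Therefore
\[
\frac{\|\xi\|^2\|\zeta\|^2}{\epsilon^2k^2}=
\begin{cases}
\Omega\big(k/(\epsilon T^3)\big)&\text{in Part 1,}\\[2pt]
\Omega\big(\min\{k/(\epsilon T^3),\ k^2/T^4\}\big)&\text{in Part 2.}
\end{cases}
\]
For small enough $c$ this ratio is at least $16$, so $\|\xi\|\|\zeta\|\ge4\epsilon k\ge2|\ip{a}{f}|$. Lemma~\ref{lem:answer} now gives a decomposition $y=v+Wg$ and a new position.

\emph{Queries.} The adversary maintains a linear isometry $A$ from a subspace $X\subseteq\R^n$ onto $V$. Whenever a projection enlarges $V$, it extends $A$ by mapping a unit vector orthogonal to $X$ to the new unit direction in $V$. It answers queries as follows.
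\begin{itemize}
\item For $Ax$: if $x\notin X$, first extend $A$ to $X+\R x$ by mapping the new unit direction to a unit vector orthogonal to $V$, $G$ and $f$, and add that vector to $V$. This preserves the position. Return $Ax$.
\item For $A^Ty$: perform the projection for $(\one,y)$, and return the preimage of $v$.
\item For $(A^TW^{-1}A)^{-1}z$: define $Az$ as in the first case, perform the projection for $(w,WAz)$, and return the preimage of $v$.
\end{itemize}

\emph{The final instance.} At the end, $V+\R a\subseteq G^\perp$ and $\dim V<n\le\dim G^\perp$. So $A$ extends to an isometry of $\R^n$ into $G^\perp$ whose range contains $a$. For each projection performed, $v$ is in the range of $A$, and $W^{-1}(y-v)=g$ is orthogonal to that range. So the preimage of $v$ is $(A^TW^{-1}A)^{-1}A^TW^{-1}y$. Since $A^TA=I$, every answer given was the true answer for this $A$. The algorithm is deterministic, so on this instance it makes the same queries and gives the same output $x$.

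By \eqref{eq:witness}, $\opt\le(1-2\epsilon)k$. On the other hand $Ax\in V$ and $f\perp V$, so
\[
\obj(x)\ge\ip{f}{b-Ax}=(1-\epsilon)k>(1+\epsilon)(1-2\epsilon)k\ge(1+\epsilon)\opt .\qedhere
\]
\end{proof}

\end{document}
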